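# A Sublinear Prophet Inequality for Intersections of Linear Matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** All known prophet inequalities for the intersection of $q$ matroids have competitive ratio linear in $q$, even for partition matroids. We prove a ratio of $O(q\log\log q/\log q)$ for any $q$ matroids representable over a common field. The bound also holds for single-minded auctions with bundles of size at most $q$. It matches the lower bound of Fotakis, Platanos and Tolias up to a factor $O(\log\log q)$.

## 1. Introduction

Agents with independent, nonnegative, integrable values from known distributions arrive one at a time. An adversary, who sees the past, chooses who arrives next. An algorithm sees each value on arrival and irrevocably accepts or rejects the agent, keeping the accepted set feasible. Its competitive ratio is the expected offline optimum divided by its own expected value.

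Zhang and Zhang [ZZ] found the optimal ratio for *unions* of easy constraints, and Zhang [Z] found it for general downward-closed constraints. For *intersections* of $q$ matroids, the following is known.

- **Upper bounds.** Kleinberg and Weinberg [KW] proved $4q-2$, and Feldman, Svensson and Zenklusen [FSZ] proved $e(q+1)$. Correa et al. [CCFPW] proved $q+1$ for unit-capacity partition matroids. MacRury, Nuti and Vondrák [MNV] proved $q+1$ for all matroids.
- **Lower bounds.** The bound $\Omega(\sqrt q)$ of [KW] was improved slightly in [SVW], and recently to $\Omega(q/\log q)$ by Fotakis, Platanos and Tolias [FPT]. All three use unit-capacity partition matroids.

Correa et al. asked for the tight ratio for partition matroids, and [SVW] asked whether asymptotically better algorithms exist. We show that they do.

A **$q$-dimensional subspace constraint** gives each agent $i$ a subspace $U_i$, of dimension at most $q$, in a finite-dimensional vector space $V$ over any field. A set of agents is feasible if the sum of their subspaces is direct.

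**Theorem 1.** *For $q\ge 3$, every $q$-dimensional subspace constraint admits a prophet inequality with ratio*
$$O\!\left(\frac{q\log\log q}{\log q}\right).$$
*If any two distinct positive values that can occur differ by a factor of at least $\log q$ (for example, $0/1$ values), the ratio is $O(q/\log q)$.*

The theorem covers two main cases.

- **Intersections of $q$ matroids represented over one field.** Delete loops, let $V$ be the direct sum of the $q$ spaces, and let $U_i$ be spanned by the $q$ vectors of agent $i$. This includes any mixture of partition, laminar, transversal, graphic and regular matroids.
- **Single-minded auctions, or hypergraph matching.** Let $U_i$ be the coordinate subspace of agent $i$'s bundle.

In both cases the optimal ratio is therefore $q/\log q$ up to a factor $O(\log\log q)$. The second bound of Theorem 1 is tight: the instance of [FPT] has values $8^{-\ell}$, and its analysis is unchanged if $8$ is replaced by any larger integer.

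Two barriers separate Theorem 1 from earlier methods. The ex-ante relaxation has integrality gap $\Omega(q)$ [CL], so no comparison with it can give a sublinear ratio. Also, $q$-dimensional matching has no polynomial-time $o(q)$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPP}$ [LST]. Our algorithm is accordingly not efficient. We do not close the $\log\log q$ gap, and the case of arbitrary matroids remains open.

**Idea of the proof.** The algorithm generates a random feasible set, the *plan*, one agent at a time, and accepts when the plan agrees with the realized value. This works if the rest of the plan does not predict any of its members too strongly.

We build the plan from a fraction $p\approx(\log q)/q$ of the prophet's solution. Each value class falls into one of two cases.

- In a *rigid* class, the subsample reveals only $O(q)$ nats per sampled element about the other values. It can then be followed directly.
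- In a *flexible* class, many elements are extremely unpredictable from a small block of the subsample. A rank argument makes the blocks nearly independent while preserving feasibility.

The classes are then combined so that they reveal little about one another.

The rigid case is an entropy form of the Poisson-tail tradeoff in [R, ZZ, Z], and uses random pinning as in [RT]. The rank argument extends the algebraic proof of the skew Bollobás inequality [L, F]. Our chains of subspaces are analogues of the chains in [FSZ] and the principal partitions in [KP, MNV].

**Conventions.** Logarithms are natural, and $H$ and $I$ denote entropy and mutual information. A *rate-$s$ set* contains each element independently with probability $s$. We use three standard facts.

- **(F1)** $\mathbb E\min\{y,\Pr[\mathcal A\mid Y]\}$ does not decrease when $Y$ is replaced by a function of $Y$ and independent randomness. This is Jensen's inequality.
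- **(F2)** Binary relative entropy satisfies $\mathrm{kl}(\rho\|\pi)\ge\rho\log(\rho/\pi)-\rho$.
- **(F3)** For positive weights $\nu$, $H(G)+\mathbb E\log\nu(G)\le\log\sum_g\nu(g)$.

## 2. From plans to algorithms

By adding private coordinates, assume that $q$ exceeds a large absolute constant and that every $U_i$ has dimension exactly $q$. Put
$$A=10^{-7}\log q,\qquad p=A/q.$$

Round values down to powers of two, and replace them by zero outside a large finite range. This loses at most a factor $4$. A **type** is a pair $e=(i,w)$ with $w>0$ and $\Pr[v_i=w]>0$. Set $w_e=w$, $U_e=U_i$ and $x_e=\frac12\Pr[v_i=w]$.

For a set $S$ of types, write $\langle S\rangle=\sum_{e\in S}U_e$, and call $S$ feasible if this sum is direct. A feasible set has at most one type of each agent.

Let $X$ contain each type $e$ independently with probability $x_e$. Let $M=M(X)$ be a maximum-weight feasible subset of $X$. With probability at least $x_e/2$, the type $e$ is the only type of its agent in $X$. So $X$ can be thinned to a copy of the set of realized types in which each agent is kept independently with probability $1/4$. Hence $\mathbb E\,w(M)$ is at least a constant fraction of the expected offline optimum.

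Given an order of the types, $S_{<e}$ denotes the part of $S$ before $e$.

**Lemma 2.** *Let $S$ be a random feasible set with $\mathbb E\,w(S)\le\Phi$. Suppose that for every fixed order of the types,*
$$\sum_e w_e\,\mathbb E\min\{x_e,\Pr[e\in S\mid S_{<e}]\}\ge\Phi/20.\tag{1}$$
*Then some online algorithm earns at least $\Phi/1600$ in expectation against every adaptive order.*

*Proof.* For an independent rate-$u$ set $P$, let
$$h(u)=\sum_e w_e\,\mathbb E\min\{x_e,\Pr[e\in S\mid P,\ S\cap(P-e)]\}.$$
Then $h\le\Phi$, and $h$ is nonincreasing by (F1). Averaging (1) over a uniformly random order gives $\int_0^1h\ge\Phi/20$, so $h(1/40)\ge\Phi/40$. For $S'=S\cap P$ with $u=1/40$, (F1) gives
$$\sum_e w_e\,\mathbb E\min\{x_e,\Pr[e\in S'\mid S'-e]\}\ge\Phi/1600.\tag{2}$$

The algorithm generates $S'$ agent by agent. When $i$ arrives, let $\pi$ be the law of $i$'s part of $S'$ (one type or none), conditional on the parts already generated. Generate this part using a maximal coupling of $\pi$ with $i$'s realized type. Accept if both equal the same type $e$. This has probability at least $\min\{x_e,\pi(e)\}$. The accepted types lie in $S'$, so they are feasible.

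The same process results from drawing $S'$ first, and then drawing each arriving value from the coupling given that agent's part. In this description, the history before $i$ arrives is a function of the other agents' parts and independent randomness. So (F1) and (2) finish the proof. ∎

## 3. Three tools

### 3.1 Tolerating side information

**Lemma 3.** *Fix an order of the types, $\kappa\ge2$, and numbers $y_e>0$. Let $S\subseteq Z$ be random sets. Let a random variable $Y_0$ determine a partition of the types into blocks. Write $Z^t$ for the part of $Z$ in block $t$, and $t(e)$ for the block of $e$. Suppose that always*
$$\Pr[e\in S\mid Y_0,\ Z^{t(e)}-e]\le y_e\exp(-2\kappa).$$
*For any random variable $Y$, put $\Delta=\sum_tH(Z^t\mid Y_0)-H(Z\mid Y_0,Y)$. Then*
$$\sum_e\mathbb E\min\{y_e,\Pr[e\in S\mid Y,S_{<e}]\}\ \ge\ \mathbb E|S|-\frac{\Delta+2\,\mathbb E|Z|}{\kappa-1}.$$

*Proof.* Let $\mathcal G_e=(Y_0,Y,Z_{<e},S_{<e})$, and define
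$$\pi_e=\Pr[e\in Z\mid Y_0,Z^{t(e)}_{<e}],\qquad\rho_e=\Pr[e\in Z\mid\mathcal G_e],\qquad\sigma_e=\Pr[e\in S\mid\mathcal G_e].$$
Given $\mathbf 1_{e\in Z}$, the bit $\mathbf 1_{e\in S}$ has entropy at most $\Pr[e\in Z]$. The chain rule therefore gives
$$\sum_e\mathbb E\,\mathrm{kl}(\rho_e\|\pi_e)=\sum_tH(Z^t\mid Y_0)-\sum_eH(\mathbf 1_{e\in Z}\mid\mathcal G_e)\le\Delta+\mathbb E|Z|.$$
Since $\sigma_e\le\rho_e$,
$$\sigma_e-\min\{y_e,\sigma_e\}\le\sigma_e\mathbf 1[\pi_e>y_e\exp(-\kappa)]+\rho_e\mathbf 1[\rho_e>\pi_e\exp(\kappa)].$$
By the hypothesis, the first term on the right has expectation at most $\exp(-\kappa)\,\mathbb E\pi_e\le\Pr[e\in Z]/(\kappa-1)$. By (F2), the second is at most $\mathrm{kl}(\rho_e\|\pi_e)/(\kappa-1)$. Sum over $e$ and apply (F1). ∎

### 3.2 Chains of subspaces

Let $\varphi(N)$ be a finite nonnegative combination of functions $\dim(W\cap N)$, where the $W$ are fixed subspaces. Start with $N_0=0$. Choose $N_k\supsetneq N_{k-1}$ to maximize
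$$\lambda_k=\frac{\varphi(N_k)-\varphi(N_{k-1})}{\dim N_k-\dim N_{k-1}},$$
and stop on reaching $V$. We call this the **chain of $\varphi$**. Maximality gives $\lambda_1\ge\lambda_2\ge\dots\ge0$ and
$$\varphi(N)-\varphi(N_{k-1})\le\lambda_k(\dim N-\dim N_{k-1})\quad\text{for all }N\supseteq N_{k-1}.\tag{3}$$

Let $g_k(U)=\dim(U\cap N_k)-\dim(U\cap N_{k-1})$. This is the dimension of the image of $U\cap N_k$ in $N_k/N_{k-1}$, so it is monotone in $U$. With $\lambda=0$ past the end of the chain, define
$$c(U)=\sum_k\lambda_kg_k(U)=\sum_k(\lambda_k-\lambda_{k+1})\dim(U\cap N_k).$$
Then
$$c(V)=\varphi(V),\qquad\varphi(U)\le c(U).\tag{4}$$
The equality is immediate. For the inequality, note that $\varphi(N+N')+\varphi(N\cap N')\ge\varphi(N)+\varphi(N')$. Together with (3), this gives
$$\varphi(U\cap N_k)-\varphi(U\cap N_{k-1})\le\varphi((U\cap N_k)+N_{k-1})-\varphi(N_{k-1})\le\lambda_kg_k(U),$$
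and we sum over $k$.

### 3.3 Recoupling

Consider finitely many finite random variables $D_t$, where $D_t$ determines a set $B^t$ of types. Call their joint law *feasible* if the sets $B^t$ are always disjoint and their union $B$ is always feasible. Write $D_{-t}$ for all the variables except $D_t$.

**Lemma 4.** *Given a feasible joint law and a cost $c$ as above, there is a feasible joint law with the same marginals and no larger $\mathbb E\,c(\langle B\rangle)$ such that, for every set $\mathcal T$ of $T\ge 1$ indices,*
$$\sum_{t\in\mathcal T}I(D_t;D_{-t})\le1+4q(1+\log T)\,\mathbb E|B|.$$

*Proof.* Among feasible laws with the given marginals and no larger expected cost, take one of maximum entropy. Fix $t$. We will recouple $D_t$ with $D_{-t}$, keeping both of their laws, keeping feasibility, and not increasing the expected cost. By maximality, the mutual information of the new coupling bounds that of the old one.

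Let $a=|B^t|$ and $n=|B|$. Let $G=(a,n)$ if $a>0$, and $G=0$ otherwise. We recouple conditionally on $G$. When $G=0$, use the independent coupling. Now fix $G=(a,n)$, and let $\mu$ be the conditional law on its support.

*Step 1: a matrix of low rank.* Choose a basis of $V$ adapted to the chain. Give coordinate $s$ the weight $\ell_s=\lambda_k$ if its basis vector is added at step $k$.

For a subspace $U$, the coordinates added after step $k$ have rank $\dim U-\dim(U\cap N_k)$ as functionals on $U$. By the matroid greedy algorithm, $c(U)$ is the least weight of a set of coordinates onto which $U$ projects bijectively.

Let $\Gamma$ be the $qn\times\dim V$ matrix with entries $\theta_{hs}z^{\ell_s}$, where $z$ and the $\theta_{hs}$ are indeterminates. Polynomials with real exponents in $z$ form an integral domain. The *order* of such a polynomial is its least $z$-exponent.

For outcomes $\omega,\omega'$, let the columns of $Q_{\omega\omega'}$ be a basis of $\langle B^t(\omega)\rangle$ followed by a basis of $\langle(B\setminus B^t)(\omega')\rangle$. Put $F_{\omega\omega'}=\det(\Gamma Q_{\omega\omega'})$.

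The maximal minors of $(\theta_{hs})$ are linearly independent. So by Cauchy–Binet, $F_{\omega\omega'}\ne0$ exactly when the two sets are disjoint with feasible union. In that case its order $c_{\omega\omega'}$ is the cost of that union. Laplace expansion along the first $qa$ columns shows that the matrix $F$ has rank at most $r=\binom{qn}{qa}$.

*Step 2: a coupling with information at most $\log(2r)$.* Minimize $\mathrm{KL}(\gamma\|\mu\otimes\mu)$ over laws $\gamma$ supported on $\{F\ne0\}$, with both marginals $\mu$ and expected cost at most $\sum_\omega\mu_\omega c_{\omega\omega}$. The diagonal coupling satisfies these constraints. By the minimax theorem, the minimum equals
$$\sup_{f,g,\ \beta\ge0}\ \Big[\sum_\omega\mu_\omega u_{\omega\omega}-\log\sum_{\omega,\omega'}\mu_\omega\mu_{\omega'}\exp(u_{\omega\omega'})\Big].\tag{5}$$
Here $u_{\omega\omega'}=f_\omega+g_{\omega'}-\beta c_{\omega\omega'}$ if $F_{\omega\omega'}\neq0$, and $u_{\omega\omega'}=-\infty$ otherwise.

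Fix $f,g,\beta$. Join distinct outcomes $\omega,\omega'$ by an edge if
$$\max\{u_{\omega\omega'},u_{\omega'\omega}\}\ge(u_{\omega\omega}+u_{\omega'\omega'})/2.$$
On an independent set of this graph, every non-identity permutation has a strictly smaller sum of $u$-entries than the identity. The $f$ and $g$ terms are the same for all permutations. So in the corresponding principal minor of $F$, every non-diagonal term either vanishes or has larger order than the diagonal term. The minor is therefore nonzero, and the independence number is at most $r$.

The Motzkin–Straus inequality [MS] says that in such a graph, every $h\ge0$ satisfies
$$\sum_\omega h_\omega^2+2\sum_{\text{edges }\omega\omega'}h_\omega h_{\omega'}\ge\Big(\sum_\omega h_\omega\Big)^2/r.$$
Take $h_\omega=\mu_\omega\exp(u_{\omega\omega}/2)$ and apply Jensen's inequality:
$$\sum_{\omega,\omega'}\mu_\omega\mu_{\omega'}\exp(u_{\omega\omega'})\ge\frac{(\sum_\omega h_\omega)^2}{2r}\ge\frac{\exp(\sum_\omega\mu_\omega u_{\omega\omega})}{2r}.$$
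Thus (5) is at most $\log(2r)$. Draw $(\omega,\omega')$ from the minimizing $\gamma$ and use the pair $(D_t(\omega),D_{-t}(\omega'))$.

*Step 3: summing.* Since $r\le T^{qa}(1+1/T)^{qn}$, for $a>0$ we have $\log(2r)\le a+qa\log T+qn/T$.

Apply (F3) with $\nu(0)=1$ and $\nu(a,n)=T^{-2a}\exp(-a-n/T)$. The total weight is at most $1+1/T$, so
$$H(G)\le\mathbb E[a(1+2\log T)+n/T]+1/T.$$
Mutual information is at most $H(G)$ plus its value conditional on $G$. Hence
$$I(D_t;D_{-t})\le(2+(q+2)\log T)\,\mathbb E|B^t|+\frac{(q+1)\,\mathbb E|B|+1}{T}.$$
Sum over $t\in\mathcal T$, using $\sum_t|B^t|=|B|$. ∎

## 4. A single value class

A **class** is the set $E$ of all types of one weight. Fix a class with $L=\mathbb E|M\cap E|>0$, and put $b=pL$. All sets in this section are subsets of $E$, apart from $X$ and $M$. Define
$$s_k=p\,4^{-k},\qquad\kappa_k=2000\,q\,2^k,\qquad\tau_k=\exp(-3\kappa_k).$$
Write $x(C)=\sum_{e\in C}x_e$. Choose $k^*\ge1$ so large that $x(E)\le L/\tau_{k^*+1}$. Set $C_{k^*+1}=E$ and $Q_{k^*}=M\cap E$.

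For $k=k^*,\dots,1$, proceed as follows. For a fixed set $P$, call $e$ **$k$-light for $P$** if the realized conditional probability satisfies
$$\Pr[e\in Q_k\mid Q_k\cap(P-e)]\le\tau_kx_e.$$
Draw a fresh rate-$s_k$ set $P_k$. Let $C_k$ be the set of types that are not $k$-light for $P_k$, and put
$$R_k=Q_k\cap P_k,\qquad Q_{k-1}=(Q_k\cap C_k)\setminus P_k.$$
The pair $(P_k,R_k)$ determines $C_k$. The conditional probabilities above have expected sum at most $L$, so
$$\mathbb E\,x(C_k)\le L/\tau_k.\tag{6}$$

Call the class **rigid** if $\mathbb E|Q_0|\ge L/3$, and **flexible** otherwise. In both cases we will construct a random set $B$ with
$$B\subseteq M\cap E,\qquad\Pr[e\in B\mid X]\le p,\qquad\mathbb E|B|\ge b/4.\tag{7}$$

**Lemma 5.** *In a rigid class there are random sets $B\subseteq Z$ such that (7) holds, $\mathbb E|Z|\le b$, and $\Pr[e\in B\mid Z-e]\le q^{-1/2}x_e$ for every $e$.*

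*Proof.* Let $J$ be a fresh rate-$p$ set, and put $Z=R_0=Q_0\cap J$. The sets $R_0,\dots,R_{k^*}$ are disjoint subsets of $X$. Let $R$ be their union. Write $\mathbf P=(P_k)_{k\ge1}$ and $\Pi=(\mathbf P,(R_k)_{k\ge1})$.

By (F3), a random subset $R'$ of a fixed set $C$ satisfies, for every $\eta>0$,
$$H(R')+\mathbb E\sum_{e\in R'}\log x_e\le\mathbb E|R'|\log(1/\eta)+\eta\,x(C).$$
Apply this to $R_k$, conditionally on $\mathbf P$ and $R_{k+1},\dots,R_{k^*}$. For $k\ge1$, take $C=C_{k+1}\cap P_k$ and $\eta=\tau_{k+1}$. For $k=0$, take $C=C_1$ and $\eta=p\tau_1$. By (6), each right side has expectation at most $4\kappa_{k+1}s_kL$. Summing over $k$ gives
$$H(\Pi,Z\mid\mathbf P)+\mathbb E\sum_{e\in R}\log x_e\le32000\,AL.$$

Let $\xi_e=\xi_e(\Pi,Z)=\Pr[e\in X\mid\Pi,Z]$. The coordinates of $X$ are independent of each other and of $\mathbf P$, so
$$\sum_{e\in E}\mathbb E\,\mathrm{kl}(\xi_e\|x_e)\le I(X;\Pi,Z)\le H(\Pi,Z\mid\mathbf P).$$
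For $e\in R$, the divergence equals $\log(1/x_e)$. Hence $\mathbb E\sum_{e\notin R}\mathrm{kl}(\xi_e\|x_e)\le32000AL$, and (F2) gives
$$\sum_{e\in E}\Pr[e\in X\setminus R,\ \xi_e>q^{1/4}x_e]\le\frac{32000AL}{\frac14\log q-1}\le\frac L{50}.\tag{8}$$

Define
$$Q'=\{e\in Q_0:\xi_e(\Pi,Z-e)\le q^{1/4}x_e\},\qquad B=Q'\cap J.$$
The event $e\in J$ is independent of $(X,\Pi,Q_0,Z-e)$. If $e\in Q_0\setminus Q'$ and $e\notin J$, then $e$ is counted in (8). Thus $(1-p)\,\mathbb E|Q_0\setminus Q'|\le L/50$. It follows that $\mathbb E|B|=p\,\mathbb E|Q'|\ge b/4$, which gives (7).

Finally, fix a value $(\pi,\zeta)$ of $(\Pi,Z-e)$. The same independence gives
$$\Pr[e\in B,\Pi=\pi,Z-e=\zeta]=\frac p{1-p}\Pr[e\in Q'\setminus J,\Pi=\pi,Z=\zeta].$$
The right side is zero unless $\xi_e(\pi,\zeta)\le q^{1/4}x_e$. Since $Q'\subseteq X$, it is always at most $2pq^{1/4}x_e\Pr[\Pi=\pi,Z-e=\zeta]$. Sum over $\pi$ and use $2pq^{1/4}\le q^{-1/2}$. ∎

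For a flexible class we use the following construction. Independently for each **level** $k=1,\dots,k^*$, draw a fresh rate-$p$ set and assign its members independently and uniformly to $4^k$ blocks $J_t$. Let $Y_0$ record the blocks of all levels.

Call $e$ **$k$-good** if it belongs to $Q_k$, lies in a level-$k$ block, and is $k$-light for that block. For a level-$k$ block $t$, define
$$Z^t=Q_k\cap J_t,\qquad B^t=\{e\in J_t:k\text{ is the largest level at which }e\text{ is good}\}.$$
The sets $B^t$ are disjoint. Let $B$ be their union.

**Lemma 6.** *In a flexible class, $B$ satisfies (7). For every level-$k$ block $t$ and every $e$,*
$$\Pr[e\in B^t\mid Y_0,\ Z^t-e]\le\tau_kx_e.\tag{9}$$

*Proof.* Inequality (9) follows from the definition of lightness, because $Y_0$ is independent of $Q_k$.

Fix $e$. Let $\mathsf{good}_k$ be the event that $e$ is $k$-good. Let $\mathsf{drop}_k$ be the event that $e\in Q_k$ and $e$ is $k$-light for $P_k$. The events $\mathsf{drop}_k$ are disjoint.

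Given that $e$ lies in a level-$k$ block, the rest of that block has the law of $P_k-e$. Therefore
$$\Pr[\mathsf{good}_k]=p\Pr[\mathsf{drop}_k].$$
This remains true conditionally on $X$ and on all sets $P_{k'}$ and blocks at levels $k'>k$. It follows that $\Pr[e\in B\mid X]\le p$. It also follows that, given $\mathsf{good}_k$, the type $e$ is good at a lower level with probability at most $p$. Hence
$$\Pr[e\in B]\ge p(1-p)\sum_k\Pr[\mathsf{drop}_k].$$

Each member of $M\cap E$ lies in $Q_0$, lies in some $P_k$, or is dropped. So the expected number dropped is at least $L-L/3-pL\ge L/3$. This gives $\mathbb E|B|\ge b/4$. ∎

## 5. Combining classes

**Proposition 7.** *Consider classes numbered $1,2,\dots$, all rigid or all flexible. Let class $j$ have weight $w_j$ and parameters $L_j$ and $b_j=pL_j$. Suppose that for every $j$,*
$$b_j\ge1,\qquad A\sum_{i<j}b_i\le b_j/100.\tag{10}$$
*Then some random feasible set satisfies the hypotheses of Lemma 2 with $\Phi=\sum_jw_jb_j$.*

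We prove this in the rest of the section. Since $q$ is large, (10) implies that the $L_j$ increase.

### 5.1 The common construction

Fix an order of the types and an ordered basis of each $U_e$. For a feasible set $B$ and a subspace $O$, list the basis vectors of the members of $B$ in order. Call a vector **$O$-redundant in $B$** if it lies in the span of $O$ and its predecessors in the list. There are exactly $\dim(\langle B\rangle\cap O)$ such vectors. They remain redundant if $B$ or $O$ is enlarged.

For any subspace $N$, the set $M$ has at most $\dim N$ vectors that are $N$-redundant. So sets $B_j$ satisfying (7) in their respective classes obey
$$\sum_j\mathbb E\dim(\langle B_j\rangle\cap N)\le p\dim N.\tag{11}$$
This statement involves only the individual laws of the $B_j$.

In each of the two cases we will specify random data $\mathcal D_j$, **independent across classes**, that determine a feasible set $B_j$ with $b_j/4\le\mathbb E|B_j|\le b_j$. We will also specify fixed subspaces $N^{(1)}\subseteq N^{(2)}\subseteq\cdots$. Put
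$$W_j=\langle B_j\rangle,\qquad O_j=N^{(j)}+\sum_{h<j}W_h.$$

Let $K_j$ consist of the members of $B_j$ that have no $O_j$-redundant vector. Obtain $S_j$ by keeping each member of $K_j$ independently with probability $1/2$. Then $S=\bigcup_jS_j$ is feasible and $\mathbb E\,w(S)\le\Phi$. In both cases we will verify that
$$\mathbb E\dim(W_j\cap O_j)\le b_j/50,\tag{12}$$
which implies $\mathbb E|S_j|\ge b_j/10$.

Next we bound what the other classes reveal about a fixed class $i$. Let $K'_j\supseteq K_j$ and $O'_j$ be obtained by replacing $B_i$ with the empty set. Put $\iota_i=\sum_{j>i}|K'_j\setminus K_j|$.

Given all the data, $S_{-i}=S\setminus S_i$ is a uniformly random subset of $\bigcup_{j\ne i}K_j$. Its relative entropy with respect to a uniformly random subset of $\bigcup_{j\ne i}K'_j$ is $\iota_i\log2$. The latter law depends only on $\mathcal D_{-i}$, which is independent of $\mathcal D_i$. Therefore
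$$I(\mathcal D_i;S_{-i})\le I(\mathcal D_i;S_{-i}\mid\mathcal D_{-i})\le\mathbb E\,\iota_i.\tag{13}$$

Counting redundant vectors, and then using the dimension formula for sums, gives
$$\begin{aligned}\iota_i&\le\sum_{j>i}\big[\dim(W_j\cap(O'_j+W_i))-\dim(W_j\cap O'_j)\big]\\&=\sum_{j>i}\big[\dim(W_i\cap(O'_j+W_j))-\dim(W_i\cap O'_j)\big].\end{aligned}\tag{14}$$
Since $O'_j+W_j\subseteq O'_{j+1}$, the last sum is at most $\dim W_i$. In particular,
$$\mathbb E\,\iota_i\le qb_i.\tag{15}$$

### 5.2 Flexible classes

Take $N^{(j)}=0$. We construct the laws of the $\mathcal D_j$ in increasing order of $j$.

Let $c$ be the cost given by the chain of $\varphi(N)=\mathbb E\dim(O_j\cap N)$. By (11), (4) and (10), the set $B$ of Lemma 6 for class $j$ satisfies
$$\mathbb E\,c(\langle B\rangle)\le p\,c(V)=p\,\mathbb E\dim O_j\le A\sum_{i<j}b_i\le b_j/100.$$

Conditionally on each value of $Y_0$, apply Lemma 4 to the variables $D_t=(Z^t,B^t)$ of all levels together. Let $\mathcal D_j$ consist of $Y_0$ and the recoupled variables, and let $B_j=\bigcup_tB^t$. Recoupling preserves (9) and all expected sizes, and does not increase the expected cost. Since $\varphi\le c$, (12) holds.

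Now fix any order of the types and a class $i$. For a level $k$, let $Z$ be the union of the level-$k$ sets $Z^t$, so $\mathbb E|Z|\le b_i$. Let $S^{(k)}$ be the part of $S_i$ that comes from level $k$. We apply Lemma 3 to $S^{(k)}\subseteq Z$ with
$$y_e=2^{-k}x_e,\qquad\kappa=\kappa_k,\qquad Y=\big(S_{-i},(S^{(k')})_{k'\ne k}\big).$$
The blocks are those of level $k$, plus one block holding all remaining types. The hypothesis of Lemma 3 follows from (9).

To bound $\Delta$, let $D'$ denote the variables $D_t$ of the other levels. Then
$$\begin{aligned}H(Z\mid Y_0,Y)&\ge H(Z\mid Y_0,D')-I(\mathcal D_i;S_{-i})-H\big((S^{(k')})_{k'\ne k}\mid D'\big),\\H(Z\mid Y_0,D')&\ge\sum_{t\text{ at level }k}\big[H(Z^t\mid Y_0)-I(D_t;D_{-t}\mid Y_0)\big].\end{aligned}$$
The last entropy in the first line is at most $b_i$, since one bit for each member of $B_i$ suffices. By Lemma 4, (13), (15) and $b_i\ge1$,
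$$\Delta\le1+4q(1+k\log4)b_i+qb_i+b_i\le13qkb_i.$$
The losses in Lemma 3, summed over all levels, are thus at most
$$\sum_{k\ge1}\frac{15qkb_i}{\kappa_k-1}\le\frac{b_i}{20}.$$

By (F1), we may reduce the conditioning at every level to the common variable $\big(S_{-i},(S^{(k)}_{<e})_k\big)$. Add the levels using
$$\min\Big\{x_e,\sum_k\sigma_k\Big\}\ge\sum_k\min\{2^{-k}x_e,\sigma_k\},$$
and then reduce the conditioning to $S_{<e}$. Class $i$ contributes at least $w_i(b_i/10-b_i/20)$ to the left side of (1). This proves (1).

### 5.3 Rigid classes

Let $\mathcal D_j=(Z_j,B_j)$ have the law given by Lemma 5. Here (15) is too weak, and we improve it by a factor $O(p)$ on weighted average.

Let $(N_k,\lambda_k)$ be the chain of
$$\varphi(N)=\sum_iw_i\,\mathbb E\dim(W_i\cap N).$$
Let $N^{(j)}$ be the largest member of the chain with dimension at most $L_j/100$. Condition (10) says that $q\sum_{i<j}b_i\le L_j/100$. Thus $\mathbb E\dim O_j\le L_j/50$, and (11) gives (12).

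**Claim.** $\sum_iw_i\,\mathbb E\,\iota_i\le2A\Phi$.

*Proof.* Write $W_{\le j}=\sum_{h\le j}W_h$, and similarly $W_{<j}$. For any subspace $N$,
$$\dim(W_{\le j}\cap N)\le\sum_{h\le j}\dim\big(W_h\cap(N+W_{<h})\big).$$
Take expectations. In the $h$th term, replace $W_h$ by an independent copy and then enlarge $W_{<h}$ to $W_{<j}$. By (11),
$$\mathbb E\dim(W_{\le j}\cap N)\le p\,(\dim N+L_j/100).\tag{16}$$

Let $j_k$ be the last class with $L_j/100<\dim N_k$, or $0$ if there is none. Split each dimension in the last line of (14) as $\sum_kg_k$, and fix $k$.

- If $j>j_k$, then $N_k\subseteq O'_j$, so the $j$th increment of $g_k$ is zero.
- If $i<j\le j_k$, then $O'_j+W_j\subseteq N_{k-1}+\sum_{h\le j_k,\,h\ne i}W_h$.

Let $\widetilde W_k$ be an independent copy of $W_{\le j_k}$. Telescoping and the monotonicity of $g_k$ give
$$\mathbb E\,\iota_i\le\sum_k\mathbb E\,g_k\big(W_i\cap(N_{k-1}+\widetilde W_k)\big).$$

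Put $N'_k=(N_{k-1}+\widetilde W_k)\cap N_k=N_{k-1}+(\widetilde W_k\cap N_k)$. Its dimension exceeds that of $N_{k-1}$ by $g_k(\widetilde W_k)$. By (3),
$$\sum_iw_i\,\mathbb E\,\iota_i\le\sum_k\mathbb E[\varphi(N'_k)-\varphi(N_{k-1})]\le\sum_k\lambda_k\,\mathbb E\,g_k(W_{\le j_k}).$$
The indices $j_k$ are nondecreasing. So for every $l$, (16) gives
$$\sum_{k\le l}\mathbb E\,g_k(W_{\le j_k})\le\mathbb E\dim(W_{\le j_l}\cap N_l)\le2p\dim N_l.$$
Since the $\lambda_k$ are nonincreasing, summation by parts bounds $\sum_iw_i\,\mathbb E\,\iota_i$ by $2p\,\varphi(V)\le2pq\Phi=2A\Phi$. ∎

Fix any order of the types. Apply Lemma 3 to $S_i\subseteq Z_i$ with a single block, $y_e=x_e$, $\kappa=\frac14\log q$ and $Y=S_{-i}$. Its hypothesis holds by Lemma 5, and $\Delta\le\mathbb E\,\iota_i$ by (13). By (F1) and the Claim, the left side of (1) is at least
$$\frac\Phi{10}-\frac{(2A+2)\Phi}{\frac14\log q-1}\ge\frac\Phi{20}.$$
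This completes the proof of Proposition 7. ∎

## 6. Proof of Theorem 1

Index the classes so that $w_j=2^{-j}$. Then $\mathbb E\,w(M)=\sum_jw_jL_j$.

**Classes with $L_j<1/p$.** The probabilities $x_e$ in such a class sum to at least $L_j$. So some agent has rounded value $w_j$ with probability at least $1-\exp(-L_j)\ge pL_j/2$. The maximum rounded value is at least half the sum of the distinct rounded values present. Hence
$$\mathbb E\max_iv_i\ge\frac p4\sum_{j:\,L_j<1/p}w_jL_j.$$
If these classes carry half of $\mathbb E\,w(M)$, use the classical single-threshold rule [SC]. It earns at least $\frac12\mathbb E\max_iv_i$ in any order, which gives ratio $O(1/p)$. Otherwise discard these classes. All remaining classes have $b_j\ge1$.

**Separating the remaining classes.** Call $j$ *dominant* if $2^{-j/2}L_j\ge2^{-i/2}L_i$ for all remaining $i<j$. If $j$ is not dominant and $i$ is the last dominant class before it, then
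$$w_jL_j\le2^{-(j-i)/2}w_iL_i.$$
So the dominant classes carry at least a quarter of the remaining weight.

Let $m=\lceil2\log_2\log q\rceil$, and keep the dominant classes whose indices lie in the best residue class modulo $m$. Successive values of $L_j$ now grow by a factor of at least $\log q$, so (10) holds. Finally, keep either the rigid classes or the flexible classes, whichever carry more weight.

The kept classes satisfy $\Phi=\Omega(p/m)\cdot\mathbb E\,w(M)$. Proposition 7 and Lemma 2 give the ratio
$$O(m/p)=O(q\log\log q/\log q).$$

Suppose now that distinct positive values differ by a factor of at least $\log q$. Then the indices of nonempty classes differ by at least $\log_2\log q-1$. Keeping every third dominant class, with the best of the three offsets, already gives (10). The ratio is then $O(1/p)=O(q/\log q)$. ∎
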